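\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.3in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\rth}{\R^3}
\newcommand{\ve}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Chord comparison and the rigidity of embedded\\
constant mean curvature surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an isometric immersion of a properly embedded surface of
nonzero constant mean curvature in $\rth$, if it has the same mean
curvature, cannot lengthen a chord on the mean convex side. The proof
is one application of the second derivative test. It follows that every
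such surface is rigid. This gives a short proof of the finite genus
rigidity and isometry extension theorems of Meeks and Tinaglia, without
their Dynamics Theorem and without Delaunay surfaces. For minimal
surfaces we rely, as they do, on published structure theorems.

\vspace{.1cm}
\noindent{\it Mathematics Subject Classification:} Primary 53A10,
Secondary 53C24, 53C42
\end{abstract}

\section{Introduction.}

This paper concerns the extent to which a complete embedded surface of
constant mean curvature in $\rth$ is determined by its metric. Surfaces
are connected and have no boundary, and {\it embedded} means injectively
immersed. A {\it $CMC$ surface} is one whose mean curvature is a nonzero
constant.

Two immersions of a surface are {\it congruent} if they differ by an
isometry of $\rth$. A surface $M\subset\rth$ of constant mean curvature
$H$ is {\it rigid} if every isometric immersion $f\colon M\to\rth$ of
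constant mean curvature $\pm H$ is congruent to the inclusion
$x\colon M\to\rth$. There is no local reason for rigidity, since a
simply-connected piece that is not totally umbilic always bends through
its associate family \cite{la}. Nevertheless, Meeks and Tinaglia
\cite{mt1} proved the following two theorems.

\begin{theorem}[Finite Genus Rigidity Theorem]\label{rigid}
Let $M$ be a complete embedded surface in $\rth$ with constant mean
curvature and finite genus. Then $M$ is rigid in each of these cases:
\begin{enumerate}
\item $M$ is minimal and is not a helicoid;
\item $M$ is a $CMC$ surface whose Gaussian curvature is bounded.
\end{enumerate}
\end{theorem}

\begin{theorem}[Finite Genus Isometry Extension Theorem]\label{extend}
Let $M$ be a complete embedded surface in $\rth$ with constant mean
curvature and finite genus, and let $G$ be the group of those isometries
of $M$ that extend to $\rth$.
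\begin{enumerate}
\item If $M$ is minimal or has bounded Gaussian curvature, then
$G={\rm Isom}(M)$.
\item In all cases $G$ has index at most two in ${\rm Isom}(M)$. In
particular, $G$ contains the square of every isometry.
\end{enumerate}
\end{theorem}

These results support a conjecture of Meeks, recorded in \cite{mt1},
that the helicoid is the only complete embedded surface of constant mean
curvature that is not rigid. Choi, Meeks and White \cite{cmw} had
settled the case of properly embedded minimal surfaces with more than
one end. Smyth and Tinaglia \cite{st} later showed that a cycle of
nonzero flux leaves room for only finitely many noncongruent immersions.

The proof for $CMC$ surfaces in \cite{mt1} finds a Delaunay surface
among the limits of translates of $M$ and then checks that its
associates do not close up. The first step needs the Dynamics Theorem
and the Minimal Element Theorem of \cite{mt2}, which in turn use
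Alexandrov reflection and the theory of ends in \cite{kks}. We replace
all of this by an elementary inequality, Theorem~\ref{chord}: a
competing immersion does not lengthen chords that lie on the mean convex
side of $M$. Very short chords then recover the second fundamental form.
The argument makes no use of the genus, and so it proves more.

\begin{theorem}\label{proper}
Every properly embedded $CMC$ surface in $\rth$ is rigid. In particular,
every complete embedded $CMC$ surface with bounded Gaussian curvature is
rigid.
\end{theorem}

To our knowledge Theorem~\ref{proper} is new. It contains item~2 of
Theorem~\ref{rigid}, and also Theorem~1.3 of \cite{mt1}, where a growth
condition on area or genus is imposed. The closest earlier result is the
congruence theorem of Ros \cite[Theorem~2]{ros} for {\it compact} mean
convex hypersurfaces, which is proved by harmonic extension and Reilly's
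formula; see also \cite{hw}. The idea of maximizing a function of two
points on an embedded curve or surface is taken from Huisken \cite{hu},
Andrews \cite{an} and Brendle \cite{br}. Adapted isometries between two
tangent planes, like the one in Lemma~\ref{linear}, appear in Neel's
couplings of Brownian motions on minimal surfaces \cite{ne}.

We should be plain about the minimal case. Item~1 of
Theorem~\ref{rigid} implies the uniqueness of the helicoid among
complete embedded nonflat minimal disks, and we do not make it
elementary. We deduce it from the published theorems collected in
Theorem~\ref{background}, by the same reduction as in \cite{mt1}; the
only gain there is that a count of poles replaces their Morse-theoretic
argument. The blow-up used for item~2 of Theorem~\ref{extend} also
follows their plan. No result of \cite{mt1} or \cite{mt2} is used.

\section{The Chord Comparison Theorem.}\label{sec2}

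In this section $M\subset\rth$ is a properly embedded surface of
constant mean curvature $H>0$. It separates $\rth$ into two regions. Let
$W$ be the closed region into which the mean curvature vector points,
and let $N$ be the unit normal pointing into $W$, so that
$\Delta x=2HN$.

\begin{definition}
A {\it chord} of $M$ is a pair of distinct points $p,q\in M$ such that
the segment $[p,q]$ lies in $W$.
\end{definition}

\begin{theorem}[Chord Comparison Theorem]\label{chord}
If $f\colon M\to\rth$ is an isometric immersion of constant mean
curvature $\pm H$, then $|f(p)-f(q)|\le|p-q|$ for every chord $(p,q)$.
\end{theorem}

The mean curvatures at $p$ and $q$ enter a second variation only when we
sum over orthonormal bases of both tangent planes. The next lemma tells
us which bases to use.

\begin{lemma}\label{linear}
Let $E_1,E_2$ be Euclidean planes and let $Q$ be a quadratic form on
$E_1\oplus E_2$ with $Q(v,0)=a|v|^2$ and $Q(0,w)=a|w|^2$ for some
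$a\in\R$. Suppose that $Q(v,w)\ge-\kappa(|v|^2+|w|^2)$ on some
two-dimensional subspace. Then there are orthonormal bases $v_1,v_2$ of
$E_1$ and $w_1,w_2$ of $E_2$ with $Q(v_i,w_i)\ge-2\kappa$ for $i=1,2$.
\end{lemma}

\begin{proof}
Write $Q(v,w)=a(|v|^2+|w|^2)+2b(v,w)$ with $b$ bilinear. The singular
value decomposition gives orthonormal bases with
$b(v_i,w_j)=t_i\delta_{ij}$ and $t_i\ge0$. The eigenvalues of $Q$ are
then $a\pm t_1$ and $a\pm t_2$. By the min-max principle the two largest,
$a+t_1$ and $a+t_2$, are at least $-\kappa$. Finally,
$Q(v_i,w_i)=2(a+t_i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{chord}]
Put $r=|p-q|$ and $\rho=|f(p)-f(q)|$, and suppose that $\rho>r$ for some
chord. For $0<\delta<\frac12$ let $\eta(x)=1-\delta^4|x|^2$, and let $B$
be the ball $\{\eta>0\}$. For distinct points $p,q\in M\cap\overline B$
define
\[
\Phi(p,q)=\frac{\rho}{1+\delta\rho}\cdot\frac{\eta(p)\eta(q)}{r}.
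\]
Let $\Lambda$ be the supremum of $\Phi$ over chords in $B$. Since
$\Phi\to\rho/r$ pointwise as $\delta\to0$, there is a fixed
$\Lambda_0>1$ such that $\Lambda\ge\Lambda_0$ for all small $\delta$.
Below, $C$ and the constants in $O(\cdot)$ depend only on $H$.

\medskip
\noindent{\it Step 1: $\Lambda$ is attained at a chord $(p,q)$, and this
pair is a local maximum of $\Phi$ on $M\times M$.}

The set $M\cap\overline B$ is compact, so on it $d_M/r\to1$ uniformly as
$r\to0$. As $\rho\le d_M$, we have $\Phi<\Lambda_0$ whenever $r$ is
small enough. Also, $\Phi$ vanishes when either point lies on
$\partial B$, and $W$ is closed. Hence $\Lambda$ is attained at a chord
$(p,q)$ in $B$.

Write $\Phi=\phi/\psi$, where $\phi=\rho/(1+\delta\rho)$ and
$\psi(a,b)=|a-b|/(\eta(a)\eta(b))$. The function $\phi$ obeys the
triangle inequality. If $m$ lies on the open segment between
$a,b\in B$, then the strict concavity of $\eta$ gives
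\[
|a-b|\,\eta(m)>|a-m|\,\eta(b)+|m-b|\,\eta(a),
\]
that is, $\psi(a,b)>\psi(a,m)+\psi(m,b)$. So if these three points lie
on $M$, then
\begin{equation}\label{split}
\Phi(a,m)\le\Lambda\ \text{ and }\ \Phi(m,b)\le\Lambda
\quad\Longrightarrow\quad\Phi(a,b)<\Lambda.
\end{equation}
By \eqref{split}, the open segment from $p$ to $q$ misses $M$, so it
lies in the interior of $W$. If $(p',q')\in M\times M$ is close to
$(p,q)$, then $[p',q']$ lies in the interior of $W$ outside small
neighborhoods of $p$ and $q$. It is therefore cut by points of $M$ into
one chord and at most two very short segments. On each piece
$\Phi\le\Lambda$, and \eqref{split} gives $\Phi(p',q')\le\Lambda$.

\medskip
\noindent{\it Step 2: The size of the cutoff terms.}

From now on everything is evaluated at $(p,q)$. Let $\eta_-\le\eta_+$ be
the two numbers $\eta(p),\eta(q)$, and set
\[
s=1+\delta\rho,\qquad \mu=\frac{r}{s\rho},\qquad
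\ve=\frac{\delta^2}{\eta_-}.
\]
The equation $\Phi=\Lambda$ gives $\mu=\eta_-\eta_+/(s^2\Lambda)$ and,
since $\phi\le1/\delta$, also $r\le\eta_-\eta_+/\delta$. The gradient of
$\eta$ is at most $2\delta^2$ on $B$, so
$\eta_+\le\eta_-+2\delta^2r\le2\eta_-$. Moreover
$(s-1)\mu^2=\delta r\mu/s$. Consequently,
\begin{equation}\label{sizes}
\mu\le\Lambda_0^{-1},\qquad \mu\ve\le\delta,\qquad r\ve\le\delta,\qquad
r\ve^2\le\delta,\qquad (s-1)\mu^2\le\delta r.
\end{equation}
On $M\cap B$ we have
$\Delta\eta=-4\delta^4(1+H\langle x,N\rangle)=O(\delta^2)$. Hence, at
both $p$ and $q$,
\begin{equation}\label{cutoff}
|\nabla\log\eta|\le2\ve,\qquad
r\,|\Delta\log\eta|\le Cr(\ve+\ve^2)\le C\delta.
\end{equation}

\noindent{\it Step 3: The first and second derivative tests.}

Move $p$ and $q$ along geodesics of $M$ with initial velocities $v$ and
$w$ of length at most one. Put
\[
e=\frac{p-q}{r},\qquad \bar e=\frac{f(p)-f(q)}{\rho},\qquad y=v-w,
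\qquad \bar y=df(v)-df(w),
\]
so that $\dot r=\langle y,e\rangle$ and
$\dot\rho=\langle\bar y,\bar e\rangle$. The first two derivatives of
$\log\phi$ with respect to $\rho$ are $\mu/r$ and $-(2s-1)\mu^2/r^2$.
The first derivative of $\log\Phi$ vanishes, so by \eqref{cutoff},
$\dot r=\mu\dot\rho+O(r\ve)$. Squaring and using \eqref{sizes}, we find
\begin{equation}\label{first}
|\dot r^2-\mu^2\dot\rho^2|\le C(\mu r\ve+r^2\ve^2)
\le C\delta\min\{r,1\}.
\end{equation}
The second derivative of $\log\Phi$ is nonpositive. Multiplying it by
$r^2$, we obtain
\[
0\ge s\mu^2|\bar y|^2-(3s-1)\mu^2\dot\rho^2-|y|^2+2\dot r^2
+r\,\big(G_p(v)+G_q(w)\big),
\]
where
\[
G_p(v)=\mu\langle\bar e,\nabla^2f(v,v)\rangle
-\langle e,\nabla^2x(v,v)\rangle+r\,\nabla^2\log\eta\,(v,v),
\]
and $G_q$ is defined in the same way with $-e,-\bar e$ in place of
$e,\bar e$. By the last inequality in \eqref{sizes}, replacing $s$ by
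$1$ costs $O(\delta r)$. After that, \eqref{first} cancels the terms in
$\dot r^2$ and $\dot\rho^2$ at the same cost. Thus
\begin{equation}\label{second}
Q(v,w)+r\,\big(G_p(v)+G_q(w)\big)\le C\delta r,
\qquad\text{where } Q(v,w)=\mu^2|\bar y|^2-|y|^2.
\end{equation}

Because $f$ is isometric, $Q(v,0)=(\mu^2-1)|v|^2$ and
$Q(0,w)=(\mu^2-1)|w|^2$. The pairs $(v,w)$ for which $y$ is parallel to
$e$ form a subspace of $T_pM\oplus T_qM$ of dimension at least two. On
it $|y|^2=\dot r^2$, while $|\bar y|^2\ge\dot\rho^2$ always. So
\eqref{first} and homogeneity give $Q\ge-C\delta r(|v|^2+|w|^2)$ on this
subspace. We sum \eqref{second} over the two pairs $(v_i,w_i)$ provided
by Lemma~\ref{linear} and divide by $r$. The result is
\begin{equation}\label{trace}
\tr G_p+\tr G_q\le C\delta.
\end{equation}

\noindent{\it Step 4: Both traces are bounded away from zero.}

Let $\bar N$ be a unit normal of $f$ at $p$, and put
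$c=-\langle e,N(p)\rangle$ and $\bar c=|\langle\bar e,\bar N\rangle|$.
The chord leaves $p$ in the direction $-e$ and lies in $W$, so $c\ge0$.
Since $\Delta x=2HN$ and $\Delta f=\pm2H\bar N$, \eqref{cutoff} gives
\[
\tr G_p\ge2H(c-\mu\bar c)-C\delta.
\]
Take $w=0$ in \eqref{first} and sum over an orthonormal basis of $T_pM$.
This yields $1-c^2=\mu^2(1-\bar c^2)+O(\delta)$, and so
\[
(c-\mu\bar c)(c+\mu\bar c)\ge1-\Lambda_0^{-2}-C\delta.
\]
The right side is positive for small $\delta$, and
$0\le c+\mu\bar c\le2$. Therefore
$\tr G_p\ge H(1-\Lambda_0^{-2})-C\delta$. The same bound holds at $q$ by
symmetry. For small $\delta$ this contradicts \eqref{trace}.
\end{proof}

\section{Background on stability and on minimal surfaces.}\label{sec3}

We first recall a standard way of recognizing planes among limit
surfaces.

\begin{lemma}\label{sheets}
Let $\Sigma$ be a complete oriented immersed surface in $\rth$. Suppose
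that over each compact domain of $\Sigma$, for $n$ large, there are two
normal graphs with the same constant mean curvature $H_n$, in the
orientation inherited from $\Sigma$. Suppose that their graphing
functions $u_n,u_n'$ tend smoothly to zero and are nowhere equal. Then
$\Sigma$ is a plane.
\end{lemma}

\begin{proof}
The function $|u_n-u_n'|$ solves a linear elliptic equation whose
coefficients converge to those of $\Delta+|A|^2$, where $A$ is the
second fundamental form. Normalize it at a fixed point. By Harnack's
inequality and a diagonal argument, we obtain in the limit a positive
solution of $\Delta u+|A|^2u=0$ on $\Sigma$. A complete oriented surface
of constant mean curvature that carries such a solution is a plane
\cite{fs,lr}.
\end{proof}

The following fact is in \cite[Theorem~6.1]{mr3}; we include its short
proof.

\begin{corollary}\label{bounded}
A complete embedded $CMC$ surface $M$ with bounded Gaussian curvature is
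properly embedded.
\end{corollary}

\begin{proof}
Otherwise there are points $p_n\in M$ that converge in $\rth$ and
satisfy $d_M(p_n,p_m)\ge n$ for $m<n$. Orient $M$ by its mean curvature
vector. The Gauss equation bounds $|A|$, so a subsequence of the pointed
oriented surfaces $(M,p_n)$ converges to a complete immersed $CMC$
surface $\Sigma$. Since $M$ is embedded, its pieces around $p_n$ and
$p_{n+1}$ are disjoint graphs over any given compact domain of $\Sigma$
when $n$ is large. By Lemma~\ref{sheets}, $\Sigma$ is a plane, which is
absurd.
\end{proof}

Next we recall the associate family \cite{la}. Consider two isometric
immersions of an oriented surface with the same constant mean curvature,
not totally umbilic. Their Hopf differentials are holomorphic and, by
the Gauss equation, have the same modulus. So they differ by a constant
factor $e^{i\theta}$.

For a nonflat minimal surface $M$ this has the following consequence. On
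the universal cover, every isometric minimal immersion $f$ of $M$ is
congruent to $\cos\theta\,x+\sin\theta\,x^*$ for some $\theta$, where
$x^*$ is the harmonic conjugate of $x$. If $f$ is not congruent to $x$,
then $\sin\theta\neq0$, so $x^*$ is single valued on $M$. In that case
$dx^*$ orients $M$, and the {\it flux} $\int_\gamma dx^*$ of every
closed curve $\gamma$ vanishes. We then say that $M$ has {\it zero
flux}.

The structure theory that we need for minimal surfaces is collected in
the next statement. None of it is used for Theorem~\ref{proper}.

\begin{theorem}\label{background}
Let $M\subset\rth$ be a complete, embedded, orientable, nonflat minimal
surface.
\begin{enumerate}
\item {\rm(\cite{cmw})} If $M$ is proper and has more than one end, then
some closed curve in $M$ has nonzero flux.
\item {\rm(\cite{mr1}, \cite[Theorem~1.1]{bb})} If $M$ is proper and has
finite genus and one end, then $M$ is conformally a compact Riemann
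surface with one puncture. After a rotation, $dx_3+i\,dx_3^*$ extends
meromorphically with a double pole there. If the genus is zero, then $M$
is a helicoid.
\item {\rm(\cite{mr2}, building on \cite{cm})} If $M$ has positive
injectivity radius, then $M$ is proper.
\item {\rm(\cite[Theorem~1.1, Proposition~4.20 and Remark~4.32]{mpr})}
If $M$ has finite genus and injectivity radius zero, then there are
compact domains of $M$ whose images $M_n$ under suitable similarities of
$\rth$ behave in one of two ways.
\begin{enumerate}
\item They converge smoothly, with multiplicity one, to a properly
embedded minimal surface that is not simply-connected.
\item They converge to a parking garage structure with two columns, and
they contain loops joining the columns whose fluxes converge to a
nonzero vector {\rm(}for this flux see also
{\rm\cite[Theorem~1.5]{mt3})}.
\end{enumerate}
\end{enumerate}
\end{theorem}

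\section{Proofs of the main theorems.}\label{sec4}

We begin with the $CMC$ case.

\begin{proof}[Proof of Theorem~\ref{proper}]
By Corollary~\ref{bounded} it suffices to treat a properly embedded
surface $M$. We keep the notation of Section~\ref{sec2}. Let $f$ be an
isometric immersion of $M$, with normal chosen so that its mean
curvature is $H$. Let $A$ and $\bar A$ be the second fundamental forms
of $x$ and $f$. They have the same trace and, by the Gauss equation, the
same determinant. So at a given point $p$ they have the same eigenvalues
$k\ge H$ and $2H-k$.

If $k=H$, then $\bar A=A$ at $p$. Suppose that $k>H$. Choose a unit
vector $v$ with $A(v,v)=k$, and let $\gamma$ be the geodesic with
$\gamma'(0)=v$. Near $p$, the region $W$ lies above a graph whose
Hessian is positive in directions close to $v$. Hence
$(\gamma(-t),\gamma(t))$ is a chord for small $t>0$. Taylor's formula
gives
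\begin{align*}
|\gamma(t)-\gamma(-t)|^2&=4t^2-\tfrac43k^2t^4+O(t^6),\\
|f(\gamma(t))-f(\gamma(-t))|^2&=4t^2-\tfrac43\bar A(v,v)^2t^4+O(t^6).
\end{align*}
By Theorem~\ref{chord}, $|\bar A(v,v)|\ge k$. Since $|2H-k|<k$, this
forces $v$ to be an eigenvector of $\bar A$ with eigenvalue $k$. So
again $\bar A=A$ at $p$. The two immersions have the same first and
second fundamental forms, and they are therefore congruent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
Item~2 is contained in Theorem~\ref{proper}. For item~1, planes are
rigid by the Gauss equation. By Section~\ref{sec3}, it remains to show
that a nonflat, complete, embedded minimal surface $M$ with finite genus
and zero flux is a helicoid.

Suppose first that $M$ is proper. By item~1 of
Theorem~\ref{background}, it has one end. By item~2, $x_3+ix_3^*$ is a
meromorphic function on a compact Riemann surface whose only pole is
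simple. So the genus is zero and $M$ is a helicoid.

If $M$ is not proper, then its injectivity radius is zero by item~3, and
item~4 applies. Zero flux rules out case~(b). In case~(a), compact
domains of the limit lift to $M_n$, so the limit has finite genus and
zero flux. By the previous paragraph it is a helicoid. This is
impossible, because it is not simply-connected.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{extend}]
An isometry $\sigma$ extends exactly when $x\circ\sigma$ is congruent to
$x$. So item~1 follows from Theorem~\ref{rigid}, except for the helicoid
$(\sinh v\cos u,\sinh v\sin u,u)$. An isometry of the helicoid preserves
the axis $v=0$, where the curvature is least, and hence has the form
$(u,v)\mapsto(\pm u+a,\pm v)$. These maps are induced by screw motions
and half-turns.

For item~2 we may assume that $M$ is a $CMC$ surface with unbounded
curvature. Let $A^\circ$ be the trace-free part of its second
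fundamental form, taken with respect to the direction of the mean
curvature vector. For an isometry $\sigma$, the Hopf differentials of
$x\circ\sigma$ and $x$ differ by a constant factor $e^{i\theta}$. It
suffices to prove that $e^{i\theta}=\pm1$. For then
$\sigma^*A^\circ=\pm A^\circ$ for every $\sigma$, and the sign is a
homomorphism on ${\rm Isom}(M)$ with kernel $G$.

By the usual point selection, there are points $p_n\in M$ such that
$\lambda_n=|A|(p_n)\to\infty$ and $|A|\le2\lambda_n$ on the intrinsic
ball of radius $n/\lambda_n$ about $p_n$. The function $|A|$ is the same
for $x$ and for $x\circ\sigma$. Translate both immersions so that $p_n$
goes to the origin, and scale them by $\lambda_n$. A subsequence
converges to a pair of isometric minimal immersions $x_\infty,y_\infty$
of one complete, oriented, nonflat surface $\Sigma$ of bounded
curvature. Their Hopf differentials still differ by $e^{i\theta}$.
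Compact domains of $\Sigma$ embed in $M$, so $\Sigma$ has finite genus.

We claim that $x_\infty$ and $y_\infty$ are injective. Each is a limit
of embeddings, so by the maximum principle any two of its local sheets
that meet coincide. It is therefore a covering map onto a complete
embedded minimal surface $S$ of bounded curvature. By item~3 of
Theorem~\ref{background}, $S$ is proper and hence two-sided. Suppose
that the covering has more than one sheet. Then the universal cover of
$S$ has two lifts to $\Sigma$ that are everywhere distinct and induce
the same orientation. They give two disjoint graphs in the rescaled
copies of $M$, to which Lemma~\ref{sheets} applies. This would make $S$
a plane, and the claim follows.

Now apply item~1 of Theorem~\ref{rigid} to the two embeddings. Either
one of them is rigid, or both are helicoids. Isometric helicoids are
congruent as sets, and their isometries extend. So in either case
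$x_\infty$ and $y_\infty$ are congruent. Their second fundamental forms
then agree up to sign, and $e^{i\theta}=\pm1$.
\end{proof}

\begin{remark}
The positivity of $H$ provides the gain in Step~4 of the proof of
Theorem~\ref{chord}, and it cannot be dropped. Vertical chords joining
consecutive sheets of a helicoid all have the same length, while the
conjugate immersion moves their endpoints arbitrarily far apart.
\end{remark}

\begin{remark}
By Theorem~\ref{proper}, a $CMC$ surface that violates the conjecture of
Meeks must fail to be proper. In particular, index two can occur in
Theorem~\ref{extend} only if there is a complete embedded $CMC$ surface
of finite genus that is not properly embedded.
\end{remark}

\begin{thebibliography}{99}

\bibitem{an} B. Andrews, {\it Noncollapsing in mean-convex mean
curvature flow}, Geom. Topol. 16 (2012), 1413--1418.

\bibitem{bb} J. Bernstein and C. Breiner, {\it Conformal structure of
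minimal surfaces with finite topology}, Comment. Math. Helv. 86 (2011),
353--381.

\bibitem{br} S. Brendle, {\it Embedded minimal tori in $S^3$ and the
Lawson conjecture}, Acta Math. 211 (2013), 177--190.

\bibitem{cmw} H. I. Choi, W. H. Meeks III and B. White, {\it A rigidity
theorem for properly embedded minimal surfaces in $\rth$},
J. Differential Geom. 32 (1990), 65--76.

\bibitem{cm} T. H. Colding and W. P. Minicozzi II, {\it The Calabi--Yau
conjectures for embedded surfaces}, Ann. of Math. 167 (2008), 211--243.

\bibitem{fs} D. Fischer-Colbrie and R. Schoen, {\it The structure of
complete stable minimal surfaces in 3-manifolds of nonnegative scalar
curvature}, Comm. Pure Appl. Math. 33 (1980), 199--211.

\bibitem{hw} F. Hang and X. Wang, {\it On a conjecture of Schroeder and
Strake}, arXiv:math/0703061.

\bibitem{hu} G. Huisken, {\it A distance comparison principle for
evolving curves}, Asian J. Math. 2 (1998), 127--133.

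\bibitem{kks} N. Korevaar, R. Kusner and B. Solomon, {\it The structure
of complete embedded surfaces with constant mean curvature},
J. Differential Geom. 30 (1989), 465--503.

\bibitem{la} H. B. Lawson, {\it Complete minimal surfaces in $S^3$},
Ann. of Math. 92 (1970), 335--374.

\bibitem{lr} F. J. L\'opez and A. Ros, {\it Complete minimal surfaces
with index one and stable constant mean curvature surfaces}, Comment.
Math. Helv. 64 (1989), 34--43.

\bibitem{mpr} W. H. Meeks III, J. P\'erez and A. Ros, {\it The local
picture theorem on the scale of topology}, J. Differential Geom. 109
(2018), 509--565.

\bibitem{mr1} W. H. Meeks III and H. Rosenberg, {\it The uniqueness of
the helicoid}, Ann. of Math. 161 (2005), 727--758.

\bibitem{mr2} W. H. Meeks III and H. Rosenberg, {\it The minimal
lamination closure theorem}, Duke Math. J. 133 (2006), 467--497.

\bibitem{mr3} W. H. Meeks III and H. Rosenberg, {\it Maximum principles
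at infinity}, J. Differential Geom. 79 (2008), 141--165.

\bibitem{mt1} W. H. Meeks III and G. Tinaglia, {\it The rigidity of
embedded constant mean curvature surfaces}, J. Reine Angew. Math. 660
(2011), 181--190; arXiv:0801.3409.

\bibitem{mt2} W. H. Meeks III and G. Tinaglia, {\it The Dynamics Theorem
for $CMC$ surfaces in $\rth$}, J. Differential Geom. 85 (2010),
141--173.

\bibitem{mt3} W. H. Meeks III and G. Tinaglia, {\it Limit lamination
theorems for $H$-surfaces}, J. Reine Angew. Math. 748 (2019), 269--296.

\bibitem{ne} R. W. Neel, {\it A martingale approach to minimal
surfaces}, J. Funct. Anal. 256 (2009), 2440--2472.

\bibitem{ros} A. Ros, {\it Compact hypersurfaces with constant scalar
curvature and a congruence theorem}, J. Differential Geom. 27 (1988),
215--220.

\bibitem{st} B. Smyth and G. Tinaglia, {\it The number of constant mean
curvature isometric immersions of a surface}, Comment. Math. Helv. 88
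(2013), 163--183.

\end{thebibliography}
\end{document}
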